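\documentclass[oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}

\title{The Betti numbers of stabilizers of free factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G_{n,k}$ be the group of automorphisms of the free group of rank $n+k$ that fix $k$ members of a basis. We prove that for $(\log n)^{40}\le k\le n$ almost all of its rational homology lies in the single dimension $2n$. The top Betti number is therefore asymptotic to the Euler characteristic, which lies between two Stirling numbers and is at least $n!$.
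\end{abstract}

\maketitle

\section{Introduction}

A large Euler characteristic forces a group to have a great deal of homology, but of its dimension it reveals only the parity. Nor does it bound the homology from above, since large Betti numbers may cancel.

Automorphism groups of free groups show both difficulties clearly. Borinsky and Vogtmann proved that the rational Euler characteristic of $\Out(F_n)$ is negative and grows factorially \cite{BV1}. They later obtained the same growth for the alternating sum of the Betti numbers \cite{BV2}, and they asked where all of the resulting classes come from. The simplest possible answer is that nearly all of them lie in the virtual cohomological dimension, so that the Euler characteristic is asymptotically one Betti number. There is some evidence for this. Bartholdi found a top-dimensional class in rank $7$ \cite{Bartholdi}. Grego, V\'itek and Willwacher computed that the top Betti number of $\Out(F_9)$ is $24$ \cite{GVW}, while its Euler characteristic is $-21$. Gaboriau and No\^us showed that the top $\ell^2$-Betti number is positive and asked whether the others vanish \cite{GN}.

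In this article we prove that the simplest answer is correct once a small number of generators are held fixed. Let
\[
G_{n,k}=\{\phi\in\Aut(F_k*F_n):\ \phi|_{F_k}=\mathrm{id}\}.
\]
For $k\ge2$ this group embeds in $\Out(F_{n+k})$ as the subgroup acting trivially on the free factor $F_k$. It has no rational homology above dimension $2n$. Write $b_i$ for its rational Betti numbers and $e(G_{n,k})=\sum_i(-1)^ib_i$.

\begin{thmx}\label{thm:A}
As $n\to\infty$, uniformly for $(\log n)^{40}\le k\le n$,
\[
\sum_{i<2n}b_i(G_{n,k})=O\Big(\frac{e(G_{n,k})}{\log n}\Big).
\]
In particular $b_{2n}(G_{n,k})\sim e(G_{n,k})$, and the sum of all Betti numbers has the same asymptotics.
\end{thmx}

Theorem~\ref{thm:A} concerns the ordinary Betti numbers of the group itself. No limit over finite covers is taken, and the fraction of generators that are fixed may tend to zero very quickly. We do not reach the case $k=0$, so the corresponding statements for $\Aut(F_n)$ and $\Out(F_n)$ are not proved here. Remark~\ref{rem:small} explains the obstacle. We have made no effort to lower the exponent $40$.

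The proof starts from a small chain complex. In Section~\ref{sec:graphs} we associate a space of chord diagrams $P_n(M)$ to a functor $M$ on Lie algebras. Let $L$ be the functor sending a Lie algebra to its underlying vector space, and $U$ the universal enveloping algebra. Let $c(N,K)$ be the number of permutations of $N$ letters with $K$ cycles.

\begin{thmx}\label{thm:B}
For $n\ge1$ and $k\ge2$, the group $H^{2n-j}(G_{n,k};\Q)$ is the $j$-th homology of the complex
\[
\cC_j=P_n(\Lambda^jL\otimes U^{\otimes k}),
\]
whose differential is the Chevalley--Eilenberg differential for the adjoint action. Moreover $e(G_{n,k})=\dim P_n(U^{\otimes(k-1)})$, and
\[
c(n+k-2,k-2)\le e(G_{n,k})\le c(n+k-1,k-1).
\]
\end{thmx}

For $k\ge3$ the lower bound is at least $n!$. In the range of Theorem~\ref{thm:A} the complex $\cC$ is larger than its Euler characteristic by at most a power of $n$, and the problem is to exhibit the remaining cancellation. We do this by giving the $k$ fixed generators three different roles. This produces a sequence of filtrations that reduces $\cC$ to a sum of elementary complexes of words. The filtrations rest on a decomposition proved in Section~\ref{sec:pins}. The dimension estimates are in Section~\ref{sec:stirling}, the complexes of words are studied in Section~\ref{sec:words}, and Section~\ref{sec:proof} completes the proof.

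Several ingredients are borrowed. Our graph complex is Kontsevich's Lie graph complex \cite{Kontsevich} with a special vertex, and we compare it with group cohomology by the method of Conant and Vogtmann \cite{CV}; see also \cite{CKV}. The decoration of the special vertex appears in the work of Turchin and Willwacher \cite{TW}. Cancelling graphs against the contraction of one distinguished edge, as in Proposition~\ref{prop:hair}, is a familiar device, used for example in \cite{LV}. The normal form behind the upper bound in Theorem~\ref{thm:B} is the one found by Chu for flat virtual tangles \cite{Chu}.

\section{Graphs and chord diagrams}\label{sec:graphs}

All vector spaces are over $\Q$, and $\Sigma_m$ is the symmetric group.

\subsection{Functors on Lie algebras}

Call a functor from Lie algebras to vector spaces \emph{standard} if it is a direct sum of direct summands of tensor powers of $L$. By the Poincar\'e--Birkhoff--Witt theorem $U\cong\Sym L$ is standard. For a finite set $J$ of letters, let $\partial^JM(\mathfrak g)$ be the part of $M(\mathfrak g*\mathrm{Lie}(J))$ that is linear in each letter of $J$. We write $\partial^m$ if $|J|=m$, and $\partial=\partial^1$. These operations satisfy the Leibniz rule for tensor products. We need two examples.

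\begin{itemize}
\item For $m\ge1$, the functor $\partial^mL$ is a sum of $(m-1)!$ copies of $U^{\otimes m}$. The copies are spanned by the left-normed brackets of $\ad(u_1)j_1,\dots,\ad(u_m)j_m$, where $j_1,\dots,j_m$ runs over the orderings of $J$ with a fixed first letter.
\item The functor $\partial^m(U^{\otimes K})$ is a sum of $K(K+1)\cdots(K+m-1)$ copies of $U^{\otimes(K+m)}$, which $\Sigma_m$ permutes freely. We picture the $K$ factors as \emph{strands}. There is one copy for each way of arranging $m$ letters along them, and its factors are the resulting \emph{segments}.
\end{itemize}
In particular $\partial$ preserves standard functors.

\subsection{A graph complex}

Let $M$ be standard. A \emph{diagram} for $M$ is a connected graph with one special vertex and an ordered set of ordinary vertices of valence at least $3$. Its half-edges are called \emph{letters}. The special vertex carries an element of $M$, evaluated on the free Lie algebra on its letters, that is linear in each letter. Each ordinary vertex carries an element of the cyclic Lie operad on its letters. The edges are oriented. Reversing an edge or exchanging two ordinary vertices changes the sign of a diagram.

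Let $E_n(M)$ be spanned by the diagrams with first Betti number $n$, graded by the number of ordinary vertices. As in Kontsevich's complex, the differential is the signed sum of the contractions of edges that are not loops, with decorations composed by substitution. Put
\[
P_n(M)=H_0(E_n(M)),\qquad P(M)=\bigoplus_nP_n(M).
\]
These constructions are additive functors of $M$. The space $P_n(M)$ is spanned by \emph{chord diagrams}, that is, by diagrams without ordinary vertices.

We use only one relation explicitly. Suppose that all letters at the special vertex have been paired, except for $x,y,z$. Let $D_x$ be obtained by replacing $x$ with $[x',x'']$ and drawing edges from $x'$ to $y$ and from $x''$ to $z$. Define $D_y$ and $D_z$ by cyclic permutation. Joining $x,y,z$ to a trivalent ordinary vertex and taking the boundary gives
\begin{equation}\label{eq:three}
D_x+D_y+D_z=0.
\end{equation}
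This is the classical Yang--Baxter relation.

\subsection{Removing a hair}

The Lie word in a tensor factor $L$ at the special vertex is called a \emph{hair}. There is an \emph{attaching map}
\[
E_{n-1}(\partial M)\longrightarrow E_n(L\otimes M),
\]
which adds a hair consisting of one letter and joins it to the extra letter of $\partial M$.

\begin{proposition}\label{prop:hair}
The attaching map is a quasi-isomorphism. For every standard $M$ the homology of $E_n(M)$ is concentrated in degree $0$.
\end{proposition}

\begin{proof}
The map identifies its source with the subcomplex in which the hair is one letter, joined to a letter of $M$. The quotient is spanned by diagrams of two kinds. In the first the hair is one letter joined to an ordinary vertex. In the second the hair has at least two letters. The second kind spans a subcomplex of the quotient, and the only term of the differential from the first kind to the second contracts the edge of the hair. This term is bijective, because a cyclic Lie word on $m+1\ge3$ letters with one letter distinguished is the same as a Lie word on the other $m$. Hence the quotient is acyclic.

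For the second assertion it suffices to treat $M=L^{\otimes s}$. It is clear if $s=0$ or $n=0$. Otherwise it follows from the first assertion by induction on $n$.
\end{proof}

\subsection{Groups}

\begin{proposition}\label{prop:model}
For $n\ge1$ and $k\ge2$ we have $H^{2n-j}(G_{n,k};\Q)\cong H_j(\cC)$.
\end{proposition}

\begin{proof}
The group $G_{n,k}$ acts on the spine of the outer space of $F_k*F_n$ relative to $F_k$, which is contractible \cite{GL}. Orbits of vertices correspond to connected graphs $\Gamma$ of rank $n$ with a special vertex, all other vertices having valence at least $3$. If $h(\Gamma)$ is the set of half-edges at the special vertex, the stabilizer is $F_k^{h(\Gamma)}\rtimes\Aut(\Gamma)$. Collapsing a forest $\Phi$ gives a map $h(\Gamma/\Phi)\to h(\Gamma)$, and the inclusion of stabilizers is the corresponding diagonal. Thus $BG_{n,k}$ is the homotopy colimit of $\Gamma\mapsto R^{h(\Gamma)}$ over isomorphisms and forest collapses, where $R$ is a rose with $k$ petals.

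The algebra $\mathbb A=H^*(R;\Q)$ maps quasi-isomorphically into the polynomial forms on $R$. So $\mathbb A^{\otimes h(\Gamma)}$ is a functorial model for the cochains on $R^{h(\Gamma)}$. Group the simplices of the spine into cubes $(\Gamma,\Phi)$ as in \cite{CV}. Then $H^*(G_{n,k};\Q)$ is computed by
\[
\bigoplus_{(\Gamma,\Phi)}\big(\det\Q^{\Phi}\otimes\mathbb A^{\otimes h(\Gamma)}\big)_{\Aut(\Gamma,\Phi)},
\]
where each edge of $\Phi$ has degree one. The differential has three parts. The first adds an edge of $\Gamma$ to $\Phi$. The second splits a non-special vertex along a new edge of $\Phi$. The third splits at least two half-edges off the special vertex along a new edge of $\Phi$, and multiplies their labels in $\mathbb A$.

Filter by the sum of $|h(\Gamma)|$ and the number of edges outside $\Phi$. This isolates the second part, which is a tensor product of complexes of trees. By Koszul duality of the commutative and Lie operads \cite{GK}, its cohomology is spanned by trivalent trees, and these become Lie words twisted by the sign representation of their letters. A component of $\Phi$ away from the special vertex becomes an ordinary vertex. A half-edge at the special vertex, together with the branch of $\Phi$ beyond it, becomes a hair labeled by $\mathbb A$. The hair has one letter if its edge is not in $\Phi$.

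As in \cite{CV}, the sign twists combine to orient the edges outside $\Phi$. An ordinary vertex with $m$ letters contains $m-3$ edges of $\Phi$, and a hair with $m$ letters contains $m-1$. So both are left odd before the labels are counted. Hairs labeled by $H^0(R)$ are therefore odd, and hairs labeled by $H^1(R)$ are even. The first part of the differential now contracts edges. The third brackets two hairs and multiplies their labels, so it is the Chevalley--Eilenberg differential of $\Lambda L\otimes\Sym(L\otimes\Q^k)$.

The projection onto trivalent trees is thus a quasi-isomorphism to the total complex of $E_n(\Lambda L\otimes U^{\otimes k})$. A diagram with $s$ hairs comes from a graph with $2n-s$ trivalent non-special vertices. If it has $v$ ordinary vertices and $j$ odd hairs, its cohomological degree is $(2n-s-v)+(s-j)=2n-v-j$. Now apply Proposition~\ref{prop:hair}.
\end{proof}

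\section{Pins and clusters}\label{sec:pins}

A hair is \emph{pinned} to a tensor factor if it consists of one letter whose edge ends in that factor. We also call such a hair a \emph{pin}. A \emph{cluster} is a set of at least two hairs, all but one of which are pinned to the remaining one, its \emph{center}. For a finite ordered set $I$, put
\[
\Pi_I=\bigoplus\ \bigotimes_{\text{blocks }\beta}\partial^{\,\beta\setminus\{\text{center}\}}L.
\]
The sum is over partitions of $I$ into blocks of size at least two, with a center in each block other than its least element.

\begin{lemma}\label{lem:decomp}
For standard $M$, the attaching maps give an isomorphism
\[
\bigoplus_{J\subset I}P(\Pi_{I\setminus J}\otimes\partial^JM)\longrightarrow P(L^{\otimes I}\otimes M).
\]
\end{lemma}

\begin{proof}
Let $i$ be the least element of $I$. By Proposition~\ref{prop:hair} and the Leibniz rule, the target is
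\[
P(L^{\otimes I\setminus i}\otimes\partial^{\{i\}}M)\ \oplus\ \bigoplus_{i'\ne i}P(L^{\otimes I\setminus\{i,i'\}}\otimes\partial^{\{i\}}L\otimes M).
\]
Apply induction on $|I|$, with $\partial^{\{i\}}M$ or $\partial^{\{i\}}L\otimes M$ in place of $M$. In the second case $i'$ is the center of a cluster whose least element is $i$.
\end{proof}

Suppose $M=M_1\otimes M_2$. The Leibniz rule refines this decomposition according to the set $J_1\subset J$ of hairs pinned to $M_1$. Applying the lemma also to $P(L^{\otimes I\setminus J'}\otimes\partial^{J'}M_1\otimes M_2)$ shows the following.
\begin{equation}\label{eq:span}
\parbox{0.8\textwidth}{The diagrams in which all hairs of $J'$ are pinned to $M_1$ span exactly the summands with $J_1\supset J'$.}
\end{equation}

The decomposition depends on the order of $I$, but it has an equivariant consequence. Let $W$ be a super vector space with a homogeneous basis of \emph{colors}. Then $\Sym(L\otimes W)$ describes unordered colored hairs. Define
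\[
Q_i(M_1;M_2)=P\big(\Sym^i(L\otimes W)\otimes M_1\otimes M_2\big)\big/\langle\text{some colored hair is pinned to }M_1\rangle.
\]
We write $Q_i(M_1)$ when $M_2=\Q$.

\begin{corollary}\label{cor:pins}
Filter $P(\Sym(L\otimes W)\otimes M_1\otimes M_2)$ by the spans of the diagrams in which all but at most $i$ colored hairs are pinned to $M_1$. The attaching maps identify the $i$-th graded piece with
\[
\bigoplus_m\big(W^{\otimes m}\otimes Q_i(\partial^mM_1;M_2)\big)_{\Sigma_m}.
\]
The same holds if $P(-)$ is replaced throughout by a functor $Q_{i'}(-)$ defined from another set of colors, or by its summand with a given number of odd hairs.
\end{corollary}

\begin{proof}
For labeled hairs the first statement is immediate from \eqref{eq:span}. The resulting isomorphism is induced by attaching maps and makes no reference to the order. It is therefore equivariant, and we may color the hairs and take coinvariants.

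By Lemma~\ref{lem:decomp} and \eqref{eq:span}, the labeled version of $Q_{i'}(M)$ is $P(\Pi_{I'}\otimes M)$ with $|I'|=i'$. This identification respects natural transformations of $M$ and attaching maps inside $M$. So the first statement applies to the labeled version, with $\Pi_{I'}$ absorbed into $M_2$. All the maps involved commute with $\Sigma_{i'}$, and we again pass to coinvariants.
\end{proof}

\section{Stirling numbers}\label{sec:stirling}

Put $p_n(K)=\dim P_n(U^{\otimes K})$ and $t_n(K)=c(n+K,K)$.

\begin{lemma}\label{lem:bounds}
For $K\ge1$ we have $t_n(K-1)\le p_n(K)\le t_n(K)$, and
\begin{equation}\label{eq:lower}
p_n(K+1)\ge\sum_{i\ge0}\binom{i+K-1}{i}p_{n-i}(K+i).
\end{equation}
\end{lemma}

\begin{proof}
Regard one of $K+1$ strands as $\Sym L$. The right side of \eqref{eq:lower} is the dimension of the lowest piece in Corollary~\ref{cor:pins}, in which all of its hairs are pinned to the other strands. The bound $p_n(K)\ge t_n(K-1)$ is trivial for $K=1$. In general it follows from \eqref{eq:lower} by induction on $n+K$, using the identity $c(N+1,K)=\sum_q\binom q{K-1}c(N,q)$.

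For the upper bound, lay the $K$ strands in order along a line, so that each chord has a left end and a right end. Suppose that on some strand a right end is immediately followed by a left end. Apply \eqref{eq:three} to this place and the other ends of the two chords, and expand the brackets. This expresses the diagram through five others. In each of them either the left end has moved to the left past the right end, or the right end has moved to the right past the left end. The number of pairs consisting of a right end and a later left end therefore drops.

Hence $P_n(U^{\otimes K})$ is spanned by the diagrams in which, on each strand, all left ends precede all right ends. In such a diagram either the first strand is empty or it begins with a left end. In the second case, given the other $n-1$ chords, the matching right end has $n-1+K$ possible positions. So these diagrams are counted by the recursion $t_n(K)=t_n(K-1)+(n-1+K)t_{n-1}(K)$, with the initial values of the Stirling numbers.
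\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The first assertion is Proposition~\ref{prop:model}. The Koszul complex $\Lambda L\otimes\Sym L$ is naturally contractible in positive weight, so the Euler characteristic of $\cC$ is $p_n(k-1)$. The bounds follow from Lemma~\ref{lem:bounds}.
\end{proof}

From now on $\ell=\lceil\log n\rceil+2$. Thus $1+\frac12+\dots+\frac1{2n}\le\ell$.

\begin{lemma}\label{lem:ratios}
For $1\le K\le n$,
\[
t_{n-i}(K+i)\le\frac{\ell^i\,t_n(K)}{K(K+1)\cdots(K+i-1)},\qquad
\frac32\le\frac{t_n(K+1)}{t_n(K)}\le1+\frac{2n\ell}K.
\]
\end{lemma}

\begin{proof}
Let $\mathrm e_q$ be the elementary symmetric polynomial. We have $c(N,q)=(N-1)!\,\mathrm e_{q-1}(1,\frac12,\dots,\frac1{N-1})$ and $q\,\mathrm e_q\le\mathrm e_1\mathrm e_{q-1}$. This gives the first inequality, and with the recursion for $t_n$ it gives the last. Finally $t_n(K)=\mathrm e_n(1,\dots,n+K-1)$, so
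\[
t_n(K+1)\ge\mathrm e_n(2,\dots,n+K)\ge\Big(1+\frac1{2n}\Big)^nt_n(K)\ge\frac32t_n(K).\qedhere
\]
\end{proof}

A cluster of $q$ hairs is said to have \emph{weight} $q-1$.

\begin{lemma}\label{lem:count}
Suppose there are $d$ colors and $1\le K\le n$. The space $P_n(\Sym(L\otimes W)\otimes U^{\otimes K})$ is spanned by diagrams whose colored hairs form $m$ pins on the strands and clusters of total weight $w$, for $m,w\ge0$. For each arrangement of colored pins and each $w$, these span a space of dimension at most $(2d^2)^wp_{n-m-w}(K+m+w)$. For given $m$ and $w$ they span a space of dimension at most
\[
t_n(K)\,\frac{(d\ell)^m}{m!}\Big(\frac{2d^2\ell}K\Big)^w.
\]
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:decomp} and expand each $\partial^{q-1}L$ into copies of $U^{\otimes(q-1)}$. After passing to coinvariants, such a copy is determined by a word of $q$ colors: the color of the center, followed by those of the other hairs in order. There are at most $2^wd^{2w}$ collections of such words of total weight $w$. There are $d^m\binom{m+K-1}m$ arrangements of colored pins. Now apply Lemmas~\ref{lem:bounds} and~\ref{lem:ratios}.
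\end{proof}

\section{A complex of words}\label{sec:words}

Fix $a=\ell^{19}$. We use even colors $1,\dots,a$ and one odd color $*$. Given $S$ \emph{sites} and $T$ \emph{positions}, define a complex $\cK(S,T)$ with basis the pairs $(\sigma,\tau)$. Here $\sigma$ assigns a color to each site, and $\tau$ assigns to each position either an even color or a site. The degree is the number of sites colored $*$.

The differential is a sum over the sites $s$ with $\sigma(s)=*$ and the positions $y$ for which $\tau(y)$ is a color $\alpha$. The corresponding term changes $\sigma(s)$ to $\alpha$ and $\tau(y)$ to $s$, with the usual sign for the odd sites preceding $s$. The Euler characteristic of $\cK(S,T)$ is
\[
\chi(S,T)=(a-1)^S(a+S)^T.
\]

\begin{proposition}\label{prop:words}
If $S\le a\ell^2$ and $T\ge a/(8\ell^4)$, then the homology of $\cK(S,T)$ has total dimension $(1+O(1/\ell))\chi(S,T)$. Its part in positive degrees has dimension $O(\chi(S,T)/\ell)$.
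\end{proposition}

\begin{proof}
Divide the even colors into $g=\ell^{12}$ sets $A_1,\dots,A_g$ of size $r=\ell^7$. Divide the sites into $g$ classes of sizes $S_i\le\ell^9$. A site of class $i$ is \emph{eligible} if its color lies in $A_i\cup\{*\}$. The first eligible site of a class, if there is one, is its \emph{leader}.

The differential never increases the number of eligible sites. Filter by this number, and then by the number of odd sites that are not leaders. Passing to an associated graded complex can only increase the Betti numbers. In the remaining terms, the leader $s_i$ of a class $i$ changes from $*$ to a color of $A_i$.

These terms preserve the leaders and the colors of all other sites. They also preserve each set $\tau^{-1}(A_i\cup\{s_i\})$, and the values of $\tau$ outside these sets. Fix these data, and let $m_i$ be the size of the $i$-th set. The corresponding summand is the tensor product, over the classes that have a leader, of two-term complexes
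\[
V^{\otimes m_i}\longrightarrow\Q^r\otimes V^{\otimes m_i},\qquad V=\Q^{A_i\cup\{s_i\}}.
\]
Suppose $m_i\ge1$. Restrict this map to the words beginning with a color, and project to the words beginning with $s_i$. The result sends $\alpha\omega$ to $\alpha\otimes s_i\omega$, so it is injective. Hence the Poincar\'e polynomial of the two-term complex, divided by $\dim V^{\otimes m_i}$, is $r-1+\kappa_i(1+z)$, where $\kappa_i\le1/(r+1)$ if $m_i\ge1$ and $\kappa_i=1$ if $m_i=0$.

For any $q$ given classes with leaders, the fraction of functions $\tau$ for which all their $m_i$ vanish is
\[
\Big(1-\frac{q(r+1)}{a+S}\Big)^T\le\exp(-q\ell/16).
\]
Expand the product over the classes and average over $\tau$. It follows that we get a coefficientwise upper bound on replacing each $\kappa_i$ by $\kappa=1/(r+1)+\exp(-\ell/16)$. Now sum over the leaders and the colors of the other sites. The Poincar\'e polynomial of $\cK(S,T)$ is coefficientwise at most $f(z)=(a+S)^T\prod_if_i(z)$, where
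\[
f_i(z)=(a-r)^{S_i}+\sum_{u=1}^{S_i}(a-r)^{u-1}\big(r-1+\kappa(1+z)\big)(a+z)^{S_i-u}.
\]
The sum telescopes at $z=-1$, giving $f_i(-1)=(a-1)^{S_i}$. Each $f_i$ is nondecreasing on $[-1,1]$. Since $S_i\le a$, on this interval
\[
\frac{f_i'(z)}{f_i(-1)}=O\Big(\frac{S_i}a\Big(\kappa+\frac{rS_i}a\Big)\Big)=O\Big(\frac{S_i}{a\ell^3}\Big).
\]
As $\sum_iS_i\le a\ell^2$, we obtain $\chi(S,T)\le f(0)\le f(1)\le(1+O(1/\ell))\chi(S,T)$. The total homology has dimension between $\chi(S,T)$ and $f(1)$. Its part in positive degrees has dimension at most $f(1)-f(0)$.
\end{proof}

\section{The asymptotic growth of the Betti numbers}\label{sec:proof}

Assume that $n$ is large and $(\log n)^{40}\le k\le n$, and write $e=e(G_{n,k})=p_n(k-1)$. Divide the $k$ strands into a set $A$ of $a=\ell^{19}$ strands, a set $B$ of $b=\lceil k/\ell^3\rceil$ strands, and the set $C$ of all others. We regard the strands of $A$ as $\Sym(L\otimes\Q^a)$, and combine them with $\Lambda L$. Then
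\[
\cC=P_n\big(\Sym(L\otimes W)\otimes U^{\otimes B}\otimes U^{\otimes C}\big),
\]
where $W$ has the even colors $1,\dots,a$ and the odd color $*$. The degree is the number of odd hairs.

\subsection{Reduction to words}

Filter $\cC$ as in Corollary~\ref{cor:pins}, with $M_1=U^{\otimes B}\otimes U^{\otimes C}$. A term of the differential either lets an odd hair act on a strand or brackets it with another hair. By \eqref{eq:three}, the bracket of two pins attached at places $y$ and $z$ is a sum of two diagrams in which the new hair is again a pin. In one it is attached at $y$, and in the other at $z$. In each case a new chord joins $y$ to $z$, and one end of this chord is bracketed with the letter to which the pin is attached.

It follows that the differential preserves the filtration. On the associated graded complex $\cC'$ three kinds of terms remain:
\begin{enumerate}
\item an odd pin acts on a strand and disappears;
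\item a pin is bracketed with an unpinned hair, giving an unpinned hair;
\item two pins merge into one, attached at one of the two old places.
\end{enumerate}
In $\cC'$ the number of pins of each color on each strand is a well-defined grading. Call the pins on $C$ \emph{sites}, and call an odd hair \emph{inert} if it is not a site.

\begin{proposition}\label{prop:reduce}
By passing to associated graded complexes finitely many times, $\cC'$ becomes a direct sum of pieces $\Omega\otimes\cK(S,T)$. Here $\Omega$ is a vector space, placed in degree equal to the number of inert hairs. The function $\sigma$ records the colors of the sites. The positions to which $\tau$ assigns a color are the even pins of $\cC'$ on $B$.
\end{proposition}

\begin{proof}
None of the three kinds of terms increases the number of inert hairs, so we filter by it. In each remaining term an odd site is used up. Such a term lowers the number $S$ of sites, with one exception: an odd site may merge with an even pin on $B$ to give an even pin at the old site. Filtering by $S$ leaves only these terms.

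Fix the number of unpinned hairs of each parity. Fix also the number of odd pins on each strand of $B$, and the number of sites on each strand of $C$. The sites are ordered along $C$, and their colors form the function $\sigma$. The part with given $\sigma$ and with $N$ even pins on $B$ is
\[
\Big((\Q^a)^{\otimes N}\otimes P'\big(\partial^NM_B\otimes U^{\otimes(|C|+S)}\big)\Big)_{\Sigma_N},
\]
taken in the appropriate rank. Here $M_B$ is a tensor power of $U$, namely the strands of $B$ cut at their odd pins. The functor $P'$ is a summand of some $Q_i$, and accounts for the unpinned hairs.

Consider the term of the differential belonging to an odd site $s$ and an even pin of color $\alpha$. It changes $\sigma(s)$ to $\alpha$. It applies the attaching map to the corresponding letter of $\partial^NM_B$, creating a hair $x$ pinned there. Finally it brackets $x$ with the letter at $s$. Up to a fixed sign, this last operation acts on the two segments adjacent to $s$ by
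\[
u_-\otimes u_+\longmapsto u_-\otimes xu_+-u_-x\otimes u_+.
\]

Filter by the sum of $N$ and the Poincar\'e--Birkhoff--Witt degree of $U^{\otimes(|C|+S)}$. That factor becomes $\Sym(L\otimes\Q^{|C|+S})$. The last operation becomes multiplication by $x\otimes v_s$, where $v_s$ is the difference of the basis vectors of the segments adjacent to $s$. The vectors $v_s$ are linearly independent. Extending them to a basis rewrites the factor as $\Sym(L\otimes\Q^S)\otimes U^{\otimes C}$. We now have a second family of hairs, whose colors are the sites. The differential turns an even pin on $B$ into a hair of color $s$ pinned at the same place.

Apply the second part of Corollary~\ref{cor:pins} to this family, with $M_1=\partial^NM_B$. The differential preserves this filtration, since it only adds a pinned hair. Write $Q'$ for the quotient functor occurring in a graded piece, and let $T$ be the total number of pins of both families on $M_B$. Summing over $N$ for fixed $T$ gives, for each $\sigma$,
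\[
\big((\Q^a\oplus\Q^S)^{\otimes T}\otimes Q'(\partial^TM_B;U^{\otimes C})\big)_{\Sigma_T}.
\]
The group $\Sigma_T$ permutes the summands of $\partial^TM_B$ freely. So this space is $(\Q^a\oplus\Q^S)^{\otimes T}\otimes\Omega$, with $\Omega$ independent of $\sigma$. The differential only changes colors, and it does so by the rule defining $\cK(S,T)$.
\end{proof}

\subsection{Atypical pieces}

Call a quantity \emph{negligible} if it is $O(n^{-3}t_n(k))$. Theorem~\ref{thm:B} and Lemma~\ref{lem:ratios} give $e\ge t_n(k-2)\ge n^{-2}t_n(k)$, so a negligible quantity is $O(e/n)$.

\begin{lemma}\label{lem:atypical}
The pieces with $S>a\ell^2$ or $T<a/(8\ell^4)$ have negligible total dimension.
\end{lemma}

\begin{proof}
It suffices to bound the part of $\cC'$ with more than $a\ell^2$ pins, or with fewer than $a/(8\ell^4)$ even pins on $B$.

First apply Lemma~\ref{lem:count} with the single color $*$ and $K=k$. It gives $\dim\cC\le2\exp(\ell)\,t_n(k)$. A diagram with $m$ pins and cluster weight $w$ has at most $m+2w$ odd hairs. So the same bound shows that the part of $\cC$ in degrees above $\ell^2$ is negligible.

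Next apply it with all $a+1$ colors and $K=k-a$. For large $n$ we have $2(a+1)^2\ell/K\le\frac12$; this is where the exponent $40$ is used. By Lemma~\ref{lem:ratios}, the part of $\cC'$ with $m$ pins has dimension at most
\[
2\Big(\frac23\Big)^at_n(k)\frac{((a+1)\ell)^m}{m!}.
\]
The sum over $m>a\ell^2$ is negligible. So is the sum over $m<a/\ell$, since there the last factors add up to $\exp(O(a\log\ell/\ell))$.

In what remains there are at most $a\ell^2\le k$ pins, of which at least $a/\ell-\ell^2\ge a/(2\ell)$ are even. Fix the number of pins of each color. All their arrangements along the $K$ strands contribute the same dimension, so we may compute proportions by choosing an arrangement of labeled pins uniformly at random. Insert the pins one at a time. Whatever has happened before, each lands on $B$ with probability at least $b/(2k)\ge1/(2\ell^3)$. By Chernoff's inequality, fewer than $a/(8\ell^4)$ even pins land on $B$ with probability at most $\exp(-a/(32\ell^4))$. The product of this with $\dim\cC$ is negligible.
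\end{proof}

\subsection{Inert hairs}

Let $X_0$ be the sum of $\chi(S,T)\dim\Omega$ over the pieces without inert hairs, and $X_+$ the same sum over all other pieces.

\begin{lemma}\label{lem:inert}
We have $X_+=O(e/\ell)$.
\end{lemma}

\begin{proof}
The number $\chi(S,T)$ counts the pairs $(\sigma,\tau)$ in which $\sigma$ avoids the colors $*$ and $1$. So $X_+$ is the dimension of the part of $\cC'$ that has positive degree and has no site of either color. By \eqref{eq:span}, this is the dimension of
\[
Y=\Big(\bigoplus_{j\ge1}\cC_j\Big)\Big/\langle\text{some hair of color $*$ or $1$ is pinned to }C\rangle.
\]

To bound $Y$, apply Lemma~\ref{lem:count} with only the three colors $*,1,2$, treating the other $k-2$ factors $U$ as strands. Consider the spanning diagrams with $u$ pins of color $*$ or $1$, with cluster weight $w$, and with $i-u-w$ pins of color $2$. Those with $i>\ell^2$ span a negligible space. In the others $u+w\ge1$, because there is an odd hair. Moreover, if the diagram is nonzero in $Y$, then the $u$ pins lie on fewer than $a+b$ specified strands.

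These $u$ pins can therefore be arranged in at most $(2(a+b))^u$ ways. They cut the strands into $k-2+u$ segments, and the pins of color $2$ can then be arranged in
\[
\binom{i-w+k-3}{i-u-w}\le\binom{i+k-3}{i-u-w}\le\binom{i+k-3}i\Big(\frac i{k-2}\Big)^{u+w}
\]
ways. Up to a negligible error, it follows that
\[
\dim Y\le\sum_{u+w\ge1}\Big(\frac{2(a+b)\ell^2}{k-2}\Big)^u\Big(\frac{18\ell^2}{k-2}\Big)^w\ \cdot\ \sum_i\binom{i+k-3}ip_{n-i}(k-2+i).
\]
The first sum is $O(1/\ell)$. By \eqref{eq:lower}, the second is at most $p_n(k-1)=e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Passing to associated graded complexes preserves the Euler characteristic, so $|e-X_0|\le X_+$. By Lemma~\ref{lem:inert}, $X_0=O(e)$.

By Theorem~\ref{thm:B} and Proposition~\ref{prop:reduce}, the sum $\sum_{i<2n}b_i$ is at most the total dimension of the homology of the pieces in positive degrees. The pieces of Lemma~\ref{lem:atypical} contribute $O(e/n)$. Proposition~\ref{prop:words} applies to all the others. Those without inert hairs contribute $O(X_0/\ell)$, and those with inert hairs contribute $O(X_+)$. Hence $\sum_{i<2n}b_i=O(e/\ell)$. There is no homology above dimension $2n$, so $b_{2n}=e+O(e/\ell)$.
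\end{proof}

\begin{remark}\label{rem:small}
The proof needs many strands for two reasons. The set $B$ must reliably receive many even pins while rarely receiving an odd one. Clusters must also be rare, and Lemma~\ref{lem:count} bounds their contribution by powers of $\ell/k$. When $k=0$ there are no strands to pin hairs to, and every hair lies in a cluster. Extending Theorem~\ref{thm:A} to $\Aut(F_n)$ by this route would require a cancellation that takes place inside a single large cluster, and we have not found one.
\end{remark}

\end{document}
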